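\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sn}{\mathbb{S}^{n-1}}
\newcommand{\rec}{\mathcal{R}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The Weighted Minkowski Problem]{The Weighted Minkowski Problem \\ without Symmetry or Normalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a measure on $\R^n$, $n\geq 2$, with continuous density. Kryvonos and Langharst showed, under evenness and growth assumptions, that a measure $\nu$ on the sphere is, up to a constant, the weighted surface area measure $S^\mu_K$ of a convex body $K$. We remove both the evenness and the constant. If $\mu$ has positive density and sublinear growth, and $\nu$ is not concentrated on a closed hemisphere, then $\nu$ is a weighted surface area measure if, and only if, it is dominated by one. If $\mu$ is also log-concave, there is a threshold $t_*$ such that
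$$S^\mu_K=t\nu$$
has, up to translation, exactly two solutions for $0<t<t_*$, one for $t=t_*$ and none for $t>t_*$. This determines the number of solutions of the Gaussian Minkowski problem for all data and in all dimensions. For infinite measures with positive log-concave density we prove uniqueness up to translation and give explicit conditions for existence, which contain Minkowski's theorem as a special case.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $n\geq 2$, and a convex body is a compact convex subset of $\R^n$ with interior points; it need not contain the origin. We write $B_2^n$ for the unit ball, $\sn$ for its boundary, $h_K(u)=\max_{x\in K}\ip xu$ for the support function of $K$, and $F(K,u)=\{x\in K:\ip xu=h_K(u)\}$ for the face with outer normal $u$. For a finite Borel measure $\nu$ on $\sn$, set
$$|\nu|=\nu(\sn),\qquad b_\nu=\int_{\sn}u\,d\nu(u),\qquad c_\nu=\min_{\theta\in\sn}\int_{\sn}\ip\theta u_+\,d\nu(u).$$
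We call $\nu$ \textit{centered} if $b_\nu=0$, and \textit{admissible} if $c_\nu>0$, that is, if $\nu$ is not concentrated on a closed hemisphere. By Minkowski's theorem \cite[Chapter 8]{Sch}, the surface area measures $S_K$ of convex bodies are exactly the centered admissible measures, and $S_K$ determines $K$ up to translation.

Let $\mu$ be a measure on $\R^n$ with continuous density $\phi\geq 0$. The \textit{weighted surface area measure} of $K$ is given, for Borel $\omega\subset\sn$, by
$$S^\mu_K(\omega)=\int_{n_K^{-1}(\omega)}\phi\,d\mathcal H^{n-1},\qquad n_K^{-1}(\omega)=\bigcup_{u\in\omega}F(K,u).$$
If $\phi>0$, then $S^\mu_K$ and $S_K$ have the same null sets, so $S^\mu_K$ is admissible. Livshyts \cite{Liv} posed the associated Minkowski problem and solved it for even data and homogeneous measures with a concavity property. Kryvonos and Langharst \cite[Theorem 1.2]{KL} proved the following general result. If $\mu$ and $\nu$ are even, $\nu$ is admissible, and for some $\beta>0$
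\begin{equation}\label{eq:lambda}
\lim_{r\to\infty}\frac{\mu(rB_2^n)^{\beta/n}}{r}=0,\qquad \lim_{r\to0}\frac{\mu(rB_2^n)^{\beta/n}}{r}=\infty,
\end{equation}
then there is a symmetric convex body $K$ with
\begin{equation}\label{eq:KL}
\nu=\mu(K)^{\frac\beta n-1}S^\mu_K.
\end{equation}
Since $\phi$ is bounded near the origin, \eqref{eq:lambda} forces $\beta<1$. The exponent $\beta=n$, at which the constant in \eqref{eq:KL} disappears, is therefore never reached. We study the equation without the constant.

\begin{question}\label{q:main}
For which measures $\nu$ on $\sn$ is there a convex body $K$ with $S^\mu_K=\nu$? How many such bodies are there?
\end{question}

For the standard Gaussian measure $\gamma_n$, this is the Gaussian Minkowski problem of Huang, Xi and Zhao \cite{HXZ}. They proved uniqueness among bodies with $\gamma_n(K)\geq\frac12$, and existence for even admissible $\nu$ with $|\nu|<1/\sqrt{2\pi}$. Feng, Liu and Xu \cite{FLX} removed the evenness. A second solution, with $\gamma_n(K)<\frac12$, was found for certain even data of small mass by Chen, Hu, Liu and Zhao \cite{CHLZ} in the plane and by Tang \cite{Tang} in higher dimensions. The closest work for general measures is that of Langharst, Liu and Tang \cite{LLT}. For a class of rotationally invariant probability measures, they obtained one solution when $|\nu|$ is small, and two when $\nu$ is moreover even. To our knowledge, the solutions have been counted only when $\nu$ is uniform; see \cite{CHLZ} and Ivaki and Milman \cite{IM}.

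Our first theorem requires no symmetry of $\mu$ or $\nu$. Its hypothesis is a weak form of the first limit in \eqref{eq:lambda} at $\beta=n$, and it holds for every finite measure. Define
$$t_*(\nu)=\sup\{t\geq 0:\ t\nu\leq S^\mu_L\text{ for some convex body }L\}.$$

\begin{theorem}\label{t:free}
Let $\mu$ have a positive continuous density, and suppose that $\liminf_{r\to\infty}\mu(rB_2^n)/r=0$. Let $\nu$ be admissible.
\begin{enumerate}
\item There is a convex body $K$ with $S^\mu_K=\nu$ if, and only if, there is a convex body $L$ with $S^\mu_L\geq\nu$.
\item One has $t_*(\nu)>0$. For every $0<t<t_*(\nu)$ there are convex bodies $K_-\subsetneq K_+$ with $S^\mu_{K_-}=S^\mu_{K_+}=t\nu$.
\end{enumerate}
\end{theorem}

Both parts can fail if $\mu(rB_2^n)=O(r)$; see Example~\ref{ex:mixed}. For log-concave densities we can count the solutions. Set
\begin{equation}\label{eq:J}
W(K)=W_\nu(K)=\int_{\sn}h_K\,d\nu,\qquad J(m)=\inf\{W(K):\mu(K)\geq m\},
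\end{equation}
where the infimum is over convex bodies and $0<m<\mu(\R^n)$.

\begin{theorem}\label{t:finite}
Let $\mu$ be a finite measure with density $e^{-V}$, where $V:\R^n\to\R$ is convex, and let $\nu$ be admissible. Then $J$ is of class $C^1$ and $t_*(\nu)=1/\min J'<\infty$. Up to translation, the equation $S^\mu_K=t\nu$ has
\begin{enumerate}
\item exactly two solutions if $0<t<t_*(\nu)$,
\item exactly one solution if $t=t_*(\nu)$,
\item no solution if $t>t_*(\nu)$.
\end{enumerate}
In the first two cases, one solution contains all the others. If $V$ is strictly convex, the words ``up to translation'' may be omitted.
\end{theorem}

For infinite log-concave measures the answer is different. Let
$$\rec=\{z\in\R^n:\ r\mapsto\phi(x+rz)\text{ is non-decreasing for every }x\in\R^n\}.$$
This is a convex cone. We will see that $\rec\neq\{0\}$ precisely when $\mu$ is infinite.

\begin{theorem}\label{t:infinite}
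Let $\mu$ be an infinite measure with density $\phi=e^{-V}$, where $V:\R^n\to\R$ is convex. If $S^\mu_K=S^\mu_L$, then $L$ is a translate of $K$.

Fix a unit vector $v\in\rec$. An admissible measure $\nu$ equals $S^\mu_K$ for some convex body $K$, provided that
\begin{equation}\label{eq:B}
\ip z{b_\nu}\geq0\ \text{ for all }z\in\rec,\text{ with equality only if }-z\in\rec,
\end{equation}
and
\begin{equation}\label{eq:A}
\int_{\sn}\ip vu_+\,d\nu(u)<\int_{v^\perp}\sup_{r\in\R}\phi(y+rv)\,dy.
\end{equation}
Conversely, \eqref{eq:A} and the inequality in \eqref{eq:B} are necessary. If $V$ is strictly convex or real analytic, then all of \eqref{eq:B} is necessary.
\end{theorem}

For $\phi\equiv1$, condition \eqref{eq:B} says that $\nu$ is centered and \eqref{eq:A} is vacuous, so we recover Minkowski's theorem. Our last theorem concerns the problem with a constant, and here the density may vanish.

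\begin{theorem}\label{t:norm}
Let $\mu\neq0$ have continuous density $\phi\geq0$, and let $\nu$ be admissible. Suppose that one of the following holds:
\begin{enumerate}[\rm(a)]
\item $\mu$ and $\nu$ are even;
\item $\mu$ is finite;
\item $\nu$ is centered and $\phi(x)\to0$ as $|x|\to\infty$.
\end{enumerate}
Then for almost every $m\in(0,\mu(\R^n))$, and for every such $m$ if $\phi>0$, there are $c>0$ and a convex body $K$ with $\mu(K)=m$ and $\nu=cS^\mu_K$. In case {\rm(a)}, $K$ can be taken symmetric. In case {\rm(c)}, equation \eqref{eq:KL} also has a solution for every $\beta\in(0,1)$.
\end{theorem}

Case (a) answers \cite[Question 1.1]{KL} for all even continuous densities, without \eqref{eq:lambda}. Case (c) removes the evenness from \eqref{eq:KL} for densities vanishing at infinity, and Example~\ref{ex:center} shows that $\nu$ must be assumed centered there. For rotationally invariant $\mu$, case (a) and the range $m\geq\frac12\mu(\R^n)$ of case (b) are in \cite{LLT}. Solutions with a constant, but without control of $\mu(K)$, were obtained in \cite{GHXY}.

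We note what these results leave open. The threshold in Theorem~\ref{t:finite} is given by variational formulas rather than in closed form. In Theorem~\ref{t:infinite}, the borderline case of \eqref{eq:B} is not decided when $V$ is neither strictly convex nor analytic. We do not treat the $L^p$ versions of the problem.

Several ideas are borrowed. Minimizing $W$ under a constraint goes back to Minkowski and Aleksandrov, and was used with prescribed $\mu(K)$ in \cite{LLT}. The monotonicity of facets in the support numbers is Aleksandrov's \cite{Al}. The pattern ``two, one, none'' is that of Ambrosetti and Prodi \cite{AP} for semilinear equations with a convex nonlinearity. Obtaining a second solution from sub- and supersolutions and a degree count is standard in that theory \cite{AH}. Here the role of the convex nonlinearity is played by the Pr\'ekopa--Leindler inequality, applied on each facet.

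The paper is organized as follows. Section~\ref{s:norm} collects basic properties of $S^\mu_K$ and proves Theorem~\ref{t:norm}. Section~\ref{s:free} contains the proof of Theorem~\ref{t:free}, and Section~\ref{s:class} the proofs of Theorems~\ref{t:finite} and~\ref{t:infinite}. Section~\ref{s:gauss} gives applications to Gaussian measures.

\section{Weighted Surface Area Measures and the Normalized Problem}\label{s:norm}
If $x,y\in K$, then $h_K(u)\geq\ip xu+\ip{y-x}u_+$. Integration gives
\begin{equation}\label{eq:coercive}
W(K)\geq\ip x{b_\nu}+c_\nu|y-x|\qquad(x,y\in K).
\end{equation}
Note that $c_{\nu_j}\to c_\nu$ whenever $\nu_j\to\nu$ weakly.

For $f\in C(\sn)$, let $[f]=\{x:\ip xu\leq f(u)\text{ for all }u\in\sn\}$. If $[f]$ is nonempty, then $W([f])\leq\int f\,d\nu$. We use the variational formula of \cite[Lemma 2.7 and Remark 2.8]{KL}: for every convex body $K$ and every $f\in C(\sn)$,
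\begin{equation}\label{eq:var}
\frac{d}{d\epsilon}\mu([h_K+\epsilon f])\Big|_{\epsilon=0}=\int_{\sn}f\,dS^\mu_K.
\end{equation}
We also use that $K\mapsto S^\mu_K$ is weakly continuous on convex bodies. This follows from the weak continuity of support measures \cite[Section 4.2]{Sch}.

Given a unit vector $z$, write
$$K=\{y+\rho z:\ y\in P_{z^\perp}K,\ g_-(y)\leq\rho\leq g_+(y)\},$$
where $P_{z^\perp}$ is the orthogonal projection. Projecting the upper boundary of $K$ gives
\begin{equation}\label{eq:chord}
\int_{\sn}\ip zu_+\,dS^\mu_K(u)=\int_{P_{z^\perp}K}\phi(y+g_+(y)z)\,dy.
\end{equation}

\begin{lemma}\label{l:basic}
Let $\phi$ be positive and continuous.
\begin{enumerate}
\item If $L\subset K$, then $S^\mu_L\leq S^\mu_K$ on the set $\{h_L=h_K\}$.
\item Let $K_j$ be a bounded sequence of convex bodies such that $S^\mu_{K_j}$ converges weakly to an admissible measure $\nu$. Then a subsequence converges to a convex body $K$ with $S^\mu_K=\nu$.
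\item For $z\in\sn$ and $r>0$ one has
$$S^\mu_{K+[0,rz]}(\sn\cap z^\perp)-S^\mu_K(\sn\cap z^\perp)\geq c\min\{r,1\},$$
where $c>0$ does not depend on $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $h_L(u)=h_K(u)$, then $F(L,u)\subset F(K,u)$.

(2) By Blaschke's theorem, a subsequence converges to a compact convex set $K$. Suppose that $K$ lies in a hyperplane, and let $z$ be a unit vector parallel to that hyperplane. Along the subsequence $\vol_{n-1}(P_{z^\perp}K_j)\to0$, so \eqref{eq:chord} gives $\int\ip zu_+d\nu=0$, a contradiction. Hence $K$ is a convex body, and weak continuity applies.

(3) For $u\perp z$ we have $F(K+[0,rz],u)=F(K,u)+[0,rz]$. The union of these faces is thus enlarged by a strip of height $r$ over the relative boundary of $P_{z^\perp}K$. This boundary has positive $\mathcal H^{n-2}$-measure, and $\phi$ is bounded below on $K+[0,z]$.
\end{proof}

\begin{lemma}\label{l:lagrange}
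Let $\nu$ be admissible. If $K$ attains the infimum $J(m)$, then $\mu(K)=m$ and $S^\mu_K=t\nu$ for some $t\geq0$. If $\mu$ and $\nu$ are even, the same holds for a minimizer among symmetric bodies.
\end{lemma}
\begin{proof}
If $\mu(K)>m$, then $[h_K-\epsilon]$ is a better competitor for small $\epsilon>0$. Next, let $f\in C(\sn)$ satisfy $\int f\,d\nu<0$. Then $\int f\,dS^\mu_K\leq0$, since otherwise \eqref{eq:var} would make $[h_K+\epsilon f]$ a better competitor. A linear functional that is non-positive on the half-space $\{\int f\,d\nu<0\}$ is a non-negative multiple of $\nu$. In the even case, use even $f$ and note that $S^\mu_K$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:norm}]
In case (a), take the infimum in \eqref{eq:J} over symmetric bodies only. We claim that the competitors with $W(K)\leq s$ are uniformly bounded. In case (a), apply \eqref{eq:coercive} with $x=0$. In case (b), choose $r$ with $\mu(\R^n\setminus rB_2^n)<m$. Every competitor meets $rB_2^n$, so \eqref{eq:coercive} yields
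\begin{equation}\label{eq:bound}
K\subset\Big(r+\frac{s+r|\nu|}{c_\nu}\Big)B_2^n.
\end{equation}
In case (c), we have $\diam K\leq s/c_\nu$, and sets of bounded diameter with $\mu(K)\geq m$ cannot escape to infinity.

By Blaschke's theorem, a minimizer $K$ exists. It has interior points because $\mu(K)>0$. By Lemma~\ref{l:lagrange}, $\mu(K)=m$ and $S^\mu_K=t\nu$ with $t\geq 0$. If $\phi>0$, then $t>0$. In general, suppose that $t=0$. Then $m_\epsilon=\mu([h_K-\epsilon])=m-o(\epsilon)$, while $J(m_\epsilon)\leq J(m)-\epsilon|\nu|$. So the monotone function $J$ has no finite derivative at $m$, and this happens only on a null set.

For the last assertion we use the functional of \cite{KL}, namely $\frac n\beta\mu(K)^{\beta/n}-W(K)$, now over all convex bodies. Since $\beta<1$ and $W$ is translation invariant, it is positive on small balls about a point where $\phi>0$. Since $\phi$ is bounded, it is at most $C(\diam K)^\beta-c_\nu\diam K$. Along a maximizing sequence, the diameters are therefore bounded and $\mu(K)$ is bounded away from zero. As before, a maximizer $K$ exists. Comparing it with $[h_K+\epsilon f]$ and using \eqref{eq:var} gives \eqref{eq:KL}.
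\end{proof}

\section{Existence for the Constant-Free Problem}\label{s:free}
In this section $\mu$ is as in Theorem~\ref{t:free}. The first solution comes from an obstacle problem.

\begin{lemma}\label{l:obstacle}
Let $\nu$ be admissible and let $S^\mu_L\geq\nu$, where $L\subset rB_2^n$. Then there is a convex body $K$ with $L\subset K\subset RB_2^n$ and $S^\mu_K=\nu$. The radius $R$ depends only on $\mu$, $r$, an upper bound for $|\nu|$ and a positive lower bound for $c_\nu$.
\end{lemma}
\begin{proof}
Choose $R>r$ with $\mu(RB_2^n)<c_\nu(R-r)-2r|\nu|$. Let $K$ maximize $\Psi=\mu-W$ among convex bodies with $L\subset K\subset RB_2^n$. If $K$ met the boundary of $RB_2^n$, then \eqref{eq:coercive} would give
$$\Psi(K)\leq\mu(RB_2^n)+r|\nu|-c_\nu(R-r)<-r|\nu|\leq\Psi(L).$$
Hence $h_K<R$. Whenever $h_L\leq h_K+\epsilon f\leq R$, maximality gives
$$\mu([h_K+\epsilon f])-\int_{\sn}(h_K+\epsilon f)\,d\nu\leq\Psi([h_K+\epsilon f])\leq\Psi(K).$$
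Taking $f\geq0$ and small $\epsilon>0$, we get $S^\mu_K\leq\nu$ from \eqref{eq:var}. If $f$ has compact support in the open set $\{h_K>h_L\}$, then both signs of $\epsilon$ are allowed, so $S^\mu_K=\nu$ on that set. On its complement, $S^\mu_K\geq S^\mu_L\geq\nu$ by Lemma~\ref{l:basic}(1).
\end{proof}

We construct the second solution first for discrete data.

\begin{lemma}\label{l:degree}
Let $P$ be an $n$-dimensional polytope with facet normals $u_1,\dots,u_N$, no two of which are opposite. Let $\nu=\sum\nu_i\delta_{u_i}$ with $0<\nu_i<S^\mu_P(\{u_i\})$. Suppose that $S^\mu_Q=\nu$ and $P\subset\operatorname{int}Q$. Then there is a convex body $M\subset Q$ with $S^\mu_M=\nu$ and $P\not\subset M$.
\end{lemma}
\begin{proof}
For $h\in\R^N$, let $P(h)=\{x:\ip x{u_i}\leq h_i\text{ for all }i\}$, which may be empty. Let $\sigma_i(h)$ be the integral of $\phi\,d\mathcal H^{n-1}$ over $P(h)\cap\{\ip x{u_i}=h_i\}$. In the coordinates $x=y+h_iu_i$, $y\in u_i^\perp$, this set is given by
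$$\ip y{u_k}\leq h_k-h_i\ip{u_i}{u_k}\qquad(k\neq i).$$
Since $u_k\neq\pm u_i$, each of these conditions defines a proper half-space of $u_i^\perp$. So $\sigma_i$ is continuous, by dominated convergence. It is also non-decreasing in $h_k$ for each $k\neq i$. If all $\sigma_i(h)$ are positive, then $M=P(h)$ is a convex body with $h_M(u_i)=h_i$ and $S^\mu_M=\sum\sigma_i(h)\delta_{u_i}$.

Put $p_i=h_P(u_i)$ and $q_i=h_Q(u_i)>p_i$. Since $S_Q$ is supported on the $u_i$, we have $Q=P(q)$. For $s\geq1$, define $G^s:\R^N\to\R^N$ by
$$G^s_i(h)=\min\{\sigma_i(h)-s\nu_i,\ q_i-h_i\}.$$
At a zero of $G^s$ we have $P(h)\subset Q$ and $\sigma_i(h)\geq s\nu_i>0$ for all $i$. Hence the zeros are bounded uniformly in $s$, and there are none when $s$ is large. The Brouwer degree of $G^1$ on a large ball is therefore $0$.

Now consider the box $U=\prod_i(p_i,q_i+1)$. On its face $h_i=p_i$ we have $\sigma_i(h)\geq\sigma_i(p)>\nu_i$, so $G^1_i>0$. On its face $h_i=q_i+1$ we have $G_i^1<0$. Thus $G^1$ has degree $(-1)^N$ on $U$, and it must have a zero $h\notin\overline U$.

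Since $h_i\leq q_i$ for all $i$, we have $h_k<p_k$ for some $k$. So $M=P(h)$ lies in $Q$ and does not contain $P$. If $h_i<q_i$, then $\sigma_i(h)=\nu_i$ by the definition of $G^1$. If $h_i=q_i$, then $\nu_i\leq\sigma_i(h)\leq\sigma_i(q)=\nu_i$. Hence $S^\mu_M=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Part (1) follows from Lemma~\ref{l:obstacle}. Adding at most one atom to $\nu$ makes it centered, so Minkowski's theorem gives a body $L$ with $S_L\geq\nu$. Then $S^\mu_L\geq(\min_L\phi)\nu$, and so $t_*(\nu)>0$.

Let $0<t<t_*(\nu)$. Rescaling $\nu$, we may assume that $t=1$. By part (1), there are $s>1$ and $L$ with $S^\mu_L=s\nu$. Choose polytopes $P_j\to L$ without parallel facets; this can be arranged by perturbing the normals of any approximating polytopes. Put $\nu_j=s^{-1}S^\mu_{P_j}$, so that $\nu_j\to\nu$ weakly.

Let $D$ be the dilation with factor $1+\epsilon$ about an interior point of $L$. Fix $\epsilon>0$ so small that $\phi(Dx)\geq s^{-1}\phi(x)$ on a neighborhood of $L$. For large $j$, we then have $S^\mu_{DP_j}\geq\nu_j$ and $P_j\subset\operatorname{int}DP_j$. Lemma~\ref{l:obstacle} gives uniformly bounded bodies $Q_j\supset DP_j$ with $S^\mu_{Q_j}=\nu_j$. Lemma~\ref{l:degree} gives $M_j\subset Q_j$ with $S^\mu_{M_j}=\nu_j$ and $P_j\not\subset M_j$.

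By Lemma~\ref{l:basic}(2), along a subsequence $M_j\to K_-$ and $Q_j\to K_+$, where $K_-\subset K_+$ are convex bodies with $S^\mu_{K_\pm}=\nu$. Since $DL\subset K_+$, the body $L$ lies in the interior of $K_+$. If $K_-=K_+$, then $P_j\subset M_j$ for large $j$, which is false.
\end{proof}

\section{Classification Results for Log-Concave Measures}\label{s:class}
In this section $\phi=e^{-V}$, with $V:\R^n\to\R$ convex. We write $K_\lambda=(1-\lambda)K+\lambda L$, and, for $p<0$,
$$M_p(a,b)=((1-\lambda)a^p+\lambda b^p)^{1/p},\qquad M_0(a,b)=a^{1-\lambda}b^\lambda.$$
We recall the Borell--Brascamp--Lieb inequality \cite{Bor,BL}. Let $0<\lambda<1$ and $-1/d<p\leq0$, and let $f_0,f_1,f\geq0$ be integrable on $\R^d$, with $\int f_0,\int f_1>0$. If $f((1-\lambda)x+\lambda y)\geq M_p(f_0(x),f_1(y))$ whenever $f_0(x)f_1(y)>0$, then
\begin{equation}\label{eq:BBL}
\int f\geq M_{p/(1+dp)}\Big(\int f_0,\int f_1\Big).
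\end{equation}
The case $p=0$ is the Pr\'ekopa--Leindler inequality. In that case, if the three integrals are equal, then $f_1$ coincides almost everywhere with a translate of $f_0$, by a theorem of Dubuc \cite{Dub}.

The next lemma is Minkowski's inequality for log-concave measures, as in \cite{Liv,KL}.

\begin{lemma}\label{l:tangent}
Let $S^\mu_K=t\nu$ with $t>0$. Then, for every convex body $L$,
$$\log\frac{\mu(L)}{\mu(K)}\leq\frac t{\mu(K)}\big(W(L)-W(K)\big).$$
If $\mu(L)=\mu(K)$ and $W(L)=W(K)$, then $L$ is a translate of $K$ and $S^\mu_L=S^\mu_K$. If in addition $V$ is strictly convex, then $L=K$.
\end{lemma}
\begin{proof}
The function $\lambda\mapsto\log\mu(K_\lambda)$ is concave by \eqref{eq:BBL}. By \eqref{eq:var}, its derivative at $0$ is the right-hand side. Under the further hypotheses, the function is constant. Dubuc's theorem then gives $L=K+z$ and $\phi(x+z)=\phi(x)$ for $x\in K$. If $V$ is strictly convex, this forces $z=0$.
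\end{proof}

We need one fact about the cone $\rec$:
\begin{equation}\label{eq:rec}
\text{if }|x_j|\to\infty,\quad\frac{x_j}{|x_j|}\to z\quad\text{and}\quad\limsup_{j\to\infty}\frac{V(x_j)}{|x_j|}\leq0,\quad\text{then }z\in\rec.
\end{equation}
Indeed, convexity along the segment $[x,x_j]$ gives $V(x+rz)\leq V(x)$ in the limit, for all $x$ and all $r>0$. Let $E=\rec\cap(-\rec)$, the subspace along which $\phi$ is constant. If $\rec=E$, then \eqref{eq:rec} shows that $V$ grows at least linearly on $E^\perp$, so $\phi$ is bounded. In particular, $\rec=\{0\}$ implies that $\mu$ is finite, and the converse is clear. Thus \eqref{eq:B} holds automatically when $\mu$ is finite.

We first show that, up to translation, the solutions of $S^\mu_K=t\nu$ for all $t>0$ form a single curve.

\begin{proposition}\label{p:curve}
Let $\nu$ be admissible and satisfy \eqref{eq:B}, and let $0<m<\mu(\R^n)$. The infimum $J(m)$ is attained. Its minimizers are exactly the bodies $K$ with $\mu(K)=m$ for which $S^\mu_K$ is a multiple of $\nu$. They are translates of each other, and they all satisfy $S^\mu_K=T(m)\nu$ with the same $T(m)>0$. Moreover:
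\begin{enumerate}
\item $J$ is of class $C^1$, $J'=1/T$, and $T(m)/m$ is non-increasing;
\item $\liminf_{m\to0}T(m)=0$;
\item if $\mu$ is finite, then $T(m)\to0$ as $m\to\mu(\R^n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K_j$ be a minimizing sequence, and let $x_j$ maximize $\phi$ on $K_j$. By \eqref{eq:B} we have $b_\nu\perp E$, so translations along $E$ preserve both $\mu$ and $W$. We may therefore assume that $x_j\in E^\perp$. By \eqref{eq:coercive},
$$\ip{x_j}{b_\nu}+\tfrac12c_\nu\diam K_j\leq C.$$
Hence $\diam K_j\leq C(1+|x_j|)$. Since $m\leq C\phi(x_j)(\diam K_j)^n$, we get $V(x_j)\leq C+n\log(1+|x_j|)$. If $(x_j)$ were unbounded, \eqref{eq:rec} would give a unit vector $z\in\rec\cap E^\perp$ with $\ip z{b_\nu}\leq0$, contradicting \eqref{eq:B}. So $(K_j)$ is bounded, and a minimizer exists. The description of the minimizers follows from Lemmas~\ref{l:lagrange} and~\ref{l:tangent}. Let $K(m)$ denote one of them.

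(1) Lemma~\ref{l:tangent} gives
$$J(m')\geq J(m)+\frac m{T(m)}\log\frac{m'}m,$$
so $J$ is a convex function of $\log m$. For small $\epsilon$ of either sign, put $m_\epsilon=\mu([h_{K(m)}+\epsilon])$. Then
$$m_\epsilon=m+\epsilon T(m)|\nu|+o(\epsilon),\qquad J(m_\epsilon)\leq J(m)+\epsilon|\nu|.$$
So the right derivative of $J$ is at most $1/T(m)$ and the left derivative is at least $1/T(m)$. By convexity, both equal $1/T(m)$. A differentiable convex function has a continuous, non-decreasing derivative, and (1) follows.

(2) Suppose that $T\geq t_0>0$ near $0$. Then the increasing function $J$ is bounded below. Since $J(\mu(x+B_2^n))\leq\ip x{b_\nu}+|\nu|$ for all $x$, we must have $b_\nu=0$. Then \eqref{eq:B} gives $\rec=E$, so $\phi$ is bounded. Testing with small balls shows that $J(0^+)\leq0$. Therefore, for small $m$,
$$c_\nu\diam K(m)\leq J(m)\leq m/t_0.$$
This gives $m\leq C(\diam K(m))^n\leq C'm^n$, which is false for small $m$ because $n\geq2$.

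(3) By (1), the limit exists. If it were positive, $J$ would be bounded above. By \eqref{eq:bound}, the bodies $K(m)$ would stay in a fixed ball as $m\to\mu(\R^n)$, which is impossible because $\phi>0$.
\end{proof}

It remains to determine the shape of the function $T$. We begin with infinite measures.

\begin{proof}[Proof of Theorem~\ref{t:infinite}]
Let $\nu$ be admissible, and put $w=\int\ip vu_+d\nu>0$. For a convex body $K$, define
$$K^r=K+[0,rv]\quad(r\geq0),\qquad K^r=K\cap(K+rv)\quad(r<0).$$
This moves the upper endpoint of each chord parallel to $v$ by $rv$, and deletes the chords that are too short. If $K^r$ is nonempty, then $h_{K^r}\leq h_K+r\ip v\cdot_+$, with equality for $r\geq0$. Since $\phi$ is non-decreasing along $v$, formula \eqref{eq:chord} gives, for both signs of $r$,
\begin{equation}\label{eq:stretch}
\mu(K^r)\geq\mu(K)+r\int_{\sn}\ip vu_+\,dS^\mu_K(u).
\end{equation}

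\textit{Uniqueness.} We claim that if $S^\mu_K=t_0\nu$, $S^\mu_L=t_1\nu$ and $\mu(K)<\mu(L)$, then $t_0<t_1$. By Lemma~\ref{l:tangent}, the number $r=(W(L)-W(K))/w$ is positive. We have $W(K^r)=W(L)$, and $W(L^{-r})\leq W(K)$ unless $L^{-r}$ is empty. The same lemma then gives $\mu(K^r)\leq\mu(L)$ and $\mu(L^{-r})\leq\mu(K)$. By \eqref{eq:stretch},
$$t_0rw\leq\mu(K^r)-\mu(K)\leq\mu(L)-\mu(K)\leq\mu(L)-\mu(L^{-r})\leq t_1rw.$$
Suppose that $t_0=t_1$. Then $\mu(K^r)=\mu(L)$, and Lemma~\ref{l:tangent} gives $S^\mu_{K^r}=S^\mu_L=S^\mu_K$. This contradicts Lemma~\ref{l:basic}(3), so the claim holds.

Consequently, $S^\mu_K=S^\mu_L=\nu$ implies $\mu(K)=\mu(L)$. Lemma~\ref{l:tangent}, applied in both directions, gives $W(K)=W(L)$, and then shows that $L$ is a translate of $K$.

\textit{Sufficiency.} By the claim and Proposition~\ref{p:curve}, $T$ is continuous and strictly increasing, with range $(0,t_\infty)$ for some $t_\infty\leq\infty$. We must show that $t_\infty>1$, so we may assume that $t_\infty<\infty$. Then $J'\geq1/t_\infty$. For any convex body $K$ and any $r>0$,
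$$W(K)+rw\geq J(\mu(K^r))\geq J(\mu(K))+\frac{\mu(K^r)-\mu(K)}{t_\infty}.$$
Divide by $r$ and let $r\to\infty$. Monotone convergence gives
$$t_\infty w\geq\int_{P_{v^\perp}K}\sup_{\rho\in\R}\phi(y+\rho v)\,dy.$$
Letting $K$ exhaust $\R^n$ and using \eqref{eq:A}, we obtain $t_\infty>1$.

\textit{Necessity.} Let $\nu=S^\mu_K$. Then \eqref{eq:A} follows from \eqref{eq:chord}, because $\phi>0$ and $K$ is bounded. For a unit vector $z\in\rec$, applying \eqref{eq:chord} to $\pm z$ gives
$$\ip z{b_\nu}=\int_{P_{z^\perp}K}\big(\phi(y+g_+(y)z)-\phi(y+g_-(y)z)\big)\,dy\geq0.$$
Equality forces $V$ to be constant on the interior chords of $K$ parallel to $z$. This is impossible if $V$ is strictly convex, and it implies $z\in E$ if $V$ is real analytic.
\end{proof}

For finite measures, the key point is that a Minkowski combination of two solutions of $S^\mu_K=\nu$ satisfies $S^\mu_{K_\lambda}\geq\nu$. For smooth bodies this expresses the concavity of $h\mapsto\log\det(D^2h+hI)-V(\nabla h)$. For general bodies we argue by approximation. To keep track of the equality case, we use the following form of the Pr\'ekopa--Leindler inequality.

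\begin{lemma}\label{l:PL}
Let $0<\lambda<1$, $\kappa\geq1$ and $d\geq1$. There are $C,\epsilon_0>0$, depending only on these parameters, with the following property. Let $F_0,F_1$ be convex bodies in $\R^d$, and let $F=(1-\lambda)F_0+\lambda F_1$. Let $f_0,f_1,f$ be continuous functions on $F_0,F_1,F$ with values in $[1/\kappa,\kappa]$, such that
$$f((1-\lambda)x+\lambda y)\geq f_0(x)^{1-\lambda}f_1(y)^\lambda,\qquad\int_{F_0}f_0=\int_{F_1}f_1=I.$$
Then, for $0\leq\epsilon\leq\epsilon_0$,
$$(1+C\epsilon^2)\int_Ff\geq(1-C\epsilon^2)I+\lambda(1-\lambda)\epsilon\,|\vol_d(F_0)-\vol_d(F_1)|.$$
\end{lemma}
\begin{proof}
Let $p=-1/(2d)$ and $a,b\in[1/\kappa,\kappa]$. Since $s\mapsto\log(1-\lambda+\lambda e^s)$ has positive second derivative, we have $M_p(a,b)\leq M_0(a,b)-c(a-b)^2$ for some $c>0$. The derivative of
$$\delta\mapsto M_p(a+\lambda\delta,\,b-(1-\lambda)\delta)$$
at $\delta=0$ vanishes when $a=b$, and so it is $O(|a-b|)$. For $|\delta|\leq1/(2\kappa)$, Taylor's formula gives
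\begin{align*}
M_p(a+\lambda\delta,\,b-(1-\lambda)\delta)&\leq M_0(a,b)-c(a-b)^2+C_1|a-b||\delta|+C_1\delta^2\\
&\leq(1+C_2\delta^2)M_0(a,b).
\end{align*}
We may thus apply \eqref{eq:BBL} to $f_0+\lambda\delta$, $f_1-(1-\lambda)\delta$ and $(1+C_2\delta^2)f$, each extended by zero. With $v_i=\vol_d(F_i)\leq\kappa I$, we obtain
\begin{align*}
(1+C_2\delta^2)\int_Ff&\geq M_{-1/d}\big(I+\lambda\delta v_0,\ I-(1-\lambda)\delta v_1\big)\\
&\geq I+\lambda(1-\lambda)\delta(v_0-v_1)-C_3\delta^2I.
\end{align*}
Now take $\delta=\pm\epsilon$, according to the sign of $v_0-v_1$.
\end{proof}

\begin{proposition}\label{p:concave}
Let $\mu$ be finite, let $\nu$ be admissible, and suppose that $T(m_0)=T(m_1)=t$. Then there are minimizers $K$ for $J(m_0)$ and $L$ for $J(m_1)$ such that
$$S^\mu_{K_\lambda}\geq t\nu\qquad\text{for all }0<\lambda<1.$$
If equality holds for some such $\lambda$, then $L$ is a translate of $K$.
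\end{proposition}
\begin{proof}
We may assume that $t=1$. Choose finitely supported admissible measures $\nu_j\to\nu$. Proposition~\ref{p:curve}, applied to $\nu_j$, gives bodies $K_j$ and $L_j$ with
$$\mu(K_j)=m_0,\qquad\mu(L_j)=m_1,\qquad S^\mu_{K_j}=s_j\nu_j,\qquad S^\mu_{L_j}=t_j\nu_j.$$
By minimality, $W_{\nu_j}(K_j)$ and $W_{\nu_j}(L_j)$ are bounded above, so both sequences of bodies are bounded by \eqref{eq:bound}. Passing to a subsequence, we may assume that $K_j\to K$ and $L_j\to L$, where $\mu(K)=m_0$ and $\mu(L)=m_1$. By weak continuity, $S^\mu_K$ and $S^\mu_L$ are multiples of $\nu$. So $K$ and $L$ are minimizers, and $s_j,t_j\to1$.

Fix $\lambda$, and put $N_j=(1-\lambda)K_j+\lambda L_j$ and $r_j=s_j^{1-\lambda}t_j^\lambda$. For each atom $u$ of $\nu_j$,
$$F(N_j,u)=(1-\lambda)F(K_j,u)+\lambda F(L_j,u).$$
Identify these three faces with their projections onto $u^\perp$. Apply Lemma~\ref{l:PL} with $d=n-1$, $f_0=\phi/s_j$, $f_1=\phi/t_j$, $f=\phi/r_j$ and $I=\nu_j(\{u\})$. The constant $\kappa$ can be chosen independently of $u$ and $j$. The measures $S_{K_j}$ and $S_{L_j}$ are concentrated on the atoms of $\nu_j$, so we obtain the inequality of measures
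\begin{equation}\label{eq:meas}
(1+C\epsilon^2)\,r_j^{-1}S^\mu_{N_j}\geq(1-C\epsilon^2)\,\nu_j+\lambda(1-\lambda)\epsilon\,\rho_j,
\end{equation}
where $\rho_j$ is the variation measure of $S_{K_j}-S_{L_j}$. Taking $\epsilon=0$ and letting $j\to\infty$ gives $S^\mu_{K_\lambda}\geq\nu$.

Suppose that $S^\mu_{K_\lambda}=\nu$. Take total masses in \eqref{eq:meas} and let $j\to\infty$. The total variation norm is weakly lower semicontinuous, so
$$\lambda(1-\lambda)\epsilon\,\|S_K-S_L\|_{\mathrm{TV}}\leq2C\epsilon^2|\nu|\qquad(0<\epsilon\leq\epsilon_0).$$
Hence $S_K=S_L$, and $L$ is a translate of $K$ by Minkowski's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
By Proposition~\ref{p:curve}, the solutions of $S^\mu_K=t\nu$ are the minimizers for those $m$ with $T(m)=t$. If such an $m$ exists, there is a largest one, $m_+(t)$, by Proposition~\ref{p:curve}(3).

\textit{Step 1: a solution $K_+$ of measure $m_+(t)$ contains every solution.} Let $K$ be a solution, and let $L=\operatorname{conv}(K\cup K_+)$. Since $h_L=\max\{h_K,h_{K_+}\}$, Lemma~\ref{l:basic}(1) gives $S^\mu_L\geq t\nu$. By Lemma~\ref{l:obstacle}, some solution contains $L$. This solution contains $K_+$ and has measure at most $m_+(t)$, so it equals $K_+$.

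\textit{Step 2: if $T(m_0)=t$ and $m_0<m_+(t)$, then $T$ exceeds $t$ somewhere in every interval $(m_0,m_0+\delta)$.} Suppose instead that $T\leq t$ on $[m_0,m_0+\delta]$. The function $\psi(m)=m-tJ(m)$ has derivative $1-t/T$, so it is non-increasing on this interval.

Take $K$ and $L$ from Proposition~\ref{p:concave}, with $m_1=m_+(t)$. By Step 1, $K\subsetneq L$. Let $\Psi=\mu-tW$. By \eqref{eq:var}, for $0<\lambda<1$,
$$\frac d{d\lambda}\Psi(K_\lambda)=\int_{\sn}(h_L-h_K)\,d(S^\mu_{K_\lambda}-t\nu)\geq0.$$
Fix $\lambda>0$ so small that $m=\mu(K_\lambda)\in(m_0,m_0+\delta)$. Then
$$\psi(m_0)=\Psi(K)\leq\Psi(K_\lambda)\leq\psi(m)\leq\psi(m_0),$$
so equality holds throughout. Thus $K_\lambda$ is a minimizer for $J(m)$, and $\psi$ is constant on $[m_0,m]$, which gives $T(m)=t$. Therefore $S^\mu_{K_\lambda}=t\nu$. By Proposition~\ref{p:concave}, $L$ is a translate of $K$, contradicting $K\subsetneq L$.

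\textit{Step 3: the shape of $T$.} By Step 2, $T$ is constant on no interval. Moreover,
\begin{equation}\label{eq:quasi}
T(m_2)\geq\min\{T(m_1),T(m_3)\}\qquad\text{whenever }m_1<m_2<m_3.
\end{equation}
Indeed, suppose that $T(m_2)$ is smaller than this minimum, which we call $t$. Let $m_0$ be the last point of $[m_1,m_2]$ at which $T=t$. Then $T<t$ on $(m_0,m_2]$, while $T$ takes the value $t$ again in $(m_2,m_3]$. This contradicts Step 2.

By \eqref{eq:quasi} and Proposition~\ref{p:curve}(2) and (3), $T$ tends to $0$ at both ends of $(0,\mu(\R^n))$. It therefore attains its maximum at some point $m_*$. It is strictly increasing up to $m_*$ and strictly decreasing after $m_*$. So $T(m)=t$ has two roots, one root or no root according as $t$ is less than, equal to or greater than $T(m_*)$. By Theorem~\ref{t:free}(1), $t_*(\nu)=T(m_*)=1/\min J'$.

Solutions of equal measure are translates, and they coincide if $V$ is strictly convex, by Lemma~\ref{l:tangent}. Solutions of different measure are strictly nested by Step 1, so they are not translates.
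\end{proof}

\section{Applications to Gaussian Measures}\label{s:gauss}
The problem in \cite{HXZ} asks for a body with the origin in its interior. We now show that this requirement does not affect solvability.

\begin{corollary}\label{c:gauss}
Let $\mu=\gamma_n$ and let $\nu$ be admissible. The equation $S^{\gamma_n}_K=\nu$ has exactly two solutions if $t_*(\nu)>1$, exactly one if $t_*(\nu)=1$, and none if $t_*(\nu)<1$. The largest solution contains the origin in its interior. Furthermore,
$$\frac1{\sqrt{2\pi}}\leq t_*(\nu)\,|\nu|\leq4n^{1/4}.$$
If $|\nu|<1/\sqrt{2\pi}$, then the two solutions satisfy $\gamma_n(K_-)<\frac12<\gamma_n(K_+)$.
\end{corollary}
\begin{proof}
The count is Theorem~\ref{t:finite}. The Gaussian isoperimetric inequality \cite{BorG} implies that a convex body of measure $\frac12$ has Gaussian surface area at least $1/\sqrt{2\pi}$. Hence $T(\frac12)|\nu|\geq1/\sqrt{2\pi}$, which gives the lower bound and the last assertion. The upper bound follows from Ball's theorem \cite{Ball} that every convex body has Gaussian surface area at most $4n^{1/4}$.

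Let $K$ be the largest solution, and let $\Psi=\gamma_n-W$. We have $T\leq1$ on $[\gamma_n(K),1)$, so $m-J(m)$ is non-increasing there. Thus $\Psi(M)\leq\Psi(K)$ for every convex body $M\supset K$.

Suppose that $K\subset\{x:\ip xz\leq0\}$ for a unit vector $z$, and let $M=K+[0,rz]$ with $r>0$ small. For $x\in K$ and $0\leq\rho\leq r$ we have $\phi(x+\rho z)\geq e^{-r^2/2}\phi(x)$. By \eqref{eq:chord}, this gives $\Psi(M)\geq\Psi(K)-Cr^3$. The faces of $K$ with $\ip zu>0$ are translated by $rz$, and those with $\ip zu<0$ are unchanged. Together with Lemma~\ref{l:basic}(3), this gives
$$|S^{\gamma_n}_M|\geq|\nu|+cr-Cr^2.$$
For small $\eta>0$, the local Steiner formula \cite[Section 4.2]{Sch} gives
$$\gamma_n(M+\eta B_2^n)-\gamma_n(M)\geq\eta(1-C\eta)|S^{\gamma_n}_M|,$$
while $W(M+\eta B_2^n)=W(M)+\eta|\nu|$. Combining these estimates, we get
$$\Psi(M+\eta B_2^n)-\Psi(K)\geq cr\eta-C(r^2\eta+\eta^2+r^3).$$
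For $\eta=r^{3/2}$ and small $r$, the right-hand side is positive, a contradiction.
\end{proof}

\begin{example}\label{ex:mixed}
Let $\mu$ be the product of $\gamma_{n-k}$ with Lebesgue measure on $\R^k$, where $1\leq k<n$. Mui, Qin and Wang \cite{MQW} posed the Minkowski problem for this measure and found symmetric solutions up to a constant. Here $\rec=\{0\}\times\R^k$. By Theorem~\ref{t:infinite}, $\nu=S^\mu_K$ for some convex body $K$ if, and only if, $\nu$ is admissible, $b_\nu\in\R^{n-k}\times\{0\}$ and, in the case $k=1$,
$$\int_{\sn}\ip{e_n}u_+\,d\nu(u)<1.$$
The body is unique up to translation.

When $k=1$, we have $\mu(rB_2^n)\leq2r$, and there are never two strictly nested solutions. Moreover, if $\nu$ is admissible and $\ip{e_n}{b_\nu}\neq0$, then small multiples of $\nu$ are dominated by weighted surface area measures, yet no multiple is one. So the growth condition in Theorem~\ref{t:free} cannot be relaxed to linear growth.
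\end{example}

\begin{example}\label{ex:center}
Suppose that \eqref{eq:KL} holds with $\mu=\gamma_n$ and $a=\beta/n\in(0,1)$. By the divergence theorem and H\"older's inequality,
$$|b_\nu|=\gamma_n(K)^{a-1}\Big|\int_Kx\,d\gamma_n(x)\Big|\leq\Big(\int_{\R^n}|x|^{1/a}\,d\gamma_n(x)\Big)^a.$$
Thus, if $\nu$ is not centered, then \eqref{eq:KL} has no solution for large multiples of $\nu$. In particular, the last assertion of Theorem~\ref{t:norm} is false without the centering assumption.
\end{example}

\end{document}
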